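# Stability of the enhanced area law under repulsive pair interactions in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of spinless fermions in one continuous dimension which repel each other with a force that is a convex function of their distance. Dipolar, screened Coulomb and exponential interactions are examples. We prove that the entanglement entropy of an interval of length $L$ equals $(\frac13+o(1))\ln L$, uniformly in the size of the system, at every density and every coupling strength. Thus the enhanced area law of the free Fermi gas survives the interaction together with its coefficient, as conformal field theory predicts. Neither integrability nor a small parameter is used. The main idea is to compute the rate at which a continuous measurement of the particle positions destroys the entanglement.

## 1. Introduction and Result

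In the ground state of the free Fermi gas on $\mathbb R^d$, the entropy of a region of diameter $L$ grows like $L^{d-1}\ln L$. This *logarithmically enhanced area law* was put forward in [Wo, GK] and proved, with its coefficient, by Leschke, Sobolev and Spitzer [LSS]. For an interval of length $L$ on the line, and with natural logarithms, their result reads
$$S(L)=\tfrac13\ln L+o(\ln L)\qquad\text{as }L\to\infty. \tag{1.1}$$

It is natural to ask which perturbations leave this law intact. Müller and Schulte [MS1] showed that the order of growth is not changed by a bounded, compactly supported external potential, and in [MS2] they identified the coefficient for $d\ge2$. Periodic potentials in $d=1$ are treated in [PS], and semiclassical traps in [MZ]. In all these works the state is quasi-free, so that the entropy is the trace of a function of a one-particle operator.

No such reduction is available once the particles interact. As recalled in [MS1], interacting chains can be much more entangled than (1.1) allows [MoS]. For gases with reasonable pair forces, however, the expectation is precise. They should be Luttinger liquids [Ha], described at large distances by a conformal field theory of central charge one. Then (1.1) should hold with the same coefficient, whatever the interaction [HLW, CC, Ko]. Rigorous support for this prediction is limited. It is known for gases that can be mapped to free fermions, see [CMV]. Renormalisation-group methods give the correlation functions of weakly interacting lattice fermions [BFM], but not their entropy. Bounds based on energy [BC, GA] give about $\sqrt L$ if the specific heat is linear. We are not aware of an earlier proof of (1.1), or of any logarithmic upper bound, for a non-integrable continuum gas.

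In this paper we prove (1.1) for a large class of repulsive interactions. We write the entropy as an integral over the strength of a position measurement. This is a quantum version of stochastic localisation [El] and of the relation between information and estimation error [GSV]. We bound the integrand with the Helffer–Sjöstrand representation [HS, NS], which was used for log-gases in [EY]. A homogenisation argument then shows that the integrand is close to a universal constant on most scales. The interaction itself need not give the gas any stiffness: we obtain the stiffness from the Pauli principle.

Fix a density $\varrho>0$. For odd $N$ consider
$$H_N:=-\frac12\sum_{j=1}^N\partial_j^2+\sum_{1\le i<j\le N}\ \sum_{l\in\mathbb Z}w\big(|x_i-x_j+lN/\varrho|\big) \tag{1.2}$$
on antisymmetric functions on a circle of length $N/\varrho$. We take the Friedrichs extension from smooth functions that vanish near coincidences. The ground state is unique. Let $S_N(L)$ be the von Neumann entropy of its restriction to the Fock space over $L^2(0,L)$.

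**Assumption 1.1.** The function $w:\,]0,\infty[\,\to[0,\infty[$ is smooth, and

(i) $w''\ge0$ and $w'''\le0$;

(ii) for some $\beta>1$, the function $w$ and each of its derivatives are $O(r^{-\beta})$ as $r\to\infty$;

(iii) $w(r)\le C(1+w(2r))$ for $r\le1$.

**Remark 1.2.** Examples are $0$, $e^{-r}$, $e^{-r}/r$, $(1+r)^{-\beta}$ and $r^{-\beta}$ with $\beta>1$. So is the interaction $r^{-1}-(r^2+a^2)^{-1/2}$ of electrons in a wire near a metallic gate. Sums, dilations and positive multiples of examples are again examples.

Our result is

**Theorem 1.3.** *Let $w$ satisfy Assumption 1.1 and let $\varrho>0$. Then*
$$\lim_{L\to\infty}\ \sup_{N\ge2\varrho L}\ \Big|\frac{S_N(L)}{\ln L}-\frac13\Big|=0 .$$

**Remarks 1.4.** (i) By Lemma A.3, the reduced states have accumulation points as $N\to\infty$, and the entropies converge along with them. Hence every thermodynamic limit of the ground states obeys (1.1).

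(ii) Impenetrable bosons with the same interaction have the same entropy of an interval. The theorem therefore covers them too.

(iii) The proof shows that the limit is a constant independent of $w$. We use (1.1) for $w=0$ only to identify its value.

(iv) We obtain no rate of convergence. The method does not cover Rényi entropies, spin, or $d\ge2$.

## 2. Proof of Theorem 1.3

Sections 2.1–2.3 concern the distribution of the particle positions. Section 2.4 expresses the entropy as the integral of a rate. We bound this rate in Section 2.5 and find its limit in Section 2.6.

### 2.1. Preliminaries

By scaling we take $\varrho=1$, and we may assume $\beta\le4$. Until the last step we replace $w$ by $w+\varepsilon r^{-4}$ with $0<\varepsilon\le1$, keeping the notation $w$. *All constants and limits are uniform in $\varepsilon$ and $N$.* The positive constants $C,c,\alpha$ may change from line to line.

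We order the particles as $x_1<\dots<x_N<x_1+N$ and put $x_{j+N}:=x_j+N$. The gaps $\eta_j:=x_{j+1}-x_j$ and the displacements $q_j:=x_j-j$ are indexed by $\mathbb Z_N$. For $f\in\ell^2(\mathbb Z_N)$ we write $|f|$ for its norm, $\bar f$ for its mean, $f^\circ:=f-\bar f$, $f'_j:=f_{j+1}-f_j$ and $q(f):=\sum_jf_jq_j$. Up to a constant, the potential energy is $U=\sum_{i=1}^N\sum_{j>i}w(x_j-x_i)$. Its Hessian is
$$U''(f,f)=\sum_{i=1}^N\sum_{j>i}a_{ij}(f_i-f_j)^2,\qquad a_{ij}:=w''(x_j-x_i).$$

On ordered configurations, the ground state is the Dirichlet ground state $\Psi=e^{-\Phi}$. It is invariant under translations and under shifts of the labels. Let $\mathbb P$ be the law of $q^\circ$ with density $\Psi^2$, and let $\|\cdot\|_r$ be the norm of $L^r(\mathbb P)$. Conjugation by $\Psi$ turns $H_N$, minus its ground-state energy, into $\mathcal L:=-\frac12\Delta+\nabla\Phi\cdot\nabla$. Let $K:=\Phi''$. Differentiating the Schrödinger equation gives
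$$\mathcal L\,\partial_j\Phi=\partial_jU,\qquad \mathcal LK+K^2=U''. \tag{2.1}$$

The term $\varepsilon r^{-4}$ serves only to justify computations. Testing the Schrödinger equation with $(\eta_j+\delta)^{-2k}\Psi$ and letting $\delta\to0$ shows that $1/\eta_j$ has all moments. By Harnack's inequality and interior estimates, the first three derivatives of $\Phi$ are bounded by a power of $1/\min_j\eta_j$. Thus the integrations by parts below have no boundary terms, the diffusions do not reach the boundary, and the stochastic integrals are martingales. No uniformity is needed here.

**Lemma 2.1.** (i) *We have $K(f,f)=\frac12\sum_{i,j}c_{ij}(f_i-f_j)^2$ with $c_{ij}\ge0$. In particular, $\mathbb P$ is log-concave.*

(ii) *For $j\ge1$ and $r>0$ we have $\mathbb P(x_j-x_0\le r)\le(Cr/j)^j$ and $\mathbb P(\eta_0>r)\le Ce^{-cr}$.*

(iii) *We have $\mathbb E(\partial_0\Phi)^2+\mathbb E\sum_{j>0}(x_j-x_0)^2a_{0j}\le C$, and $\mathbb Ea_{0j}\le Cj^{-\beta-2}$ for $j\ge C$.*

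*Proof.* (i) The heat kernel, the indicator of the ordered configurations and $e^{-tU}$ are log-supermodular. This property is preserved by products, marginals and pointwise limits [KR]. By Trotter's formula it holds for $e^{-tH_N}1$, and letting $t\to\infty$ gives it for $\Psi$. So $K_{ij}\le0$ for $i\ne j$. The rows of $K$ sum to zero by translation invariance.

(ii) A trial state with one particle near each integer bounds the energy per particle. Hence, for $j<N$, the log-concave density of $(x_i-x_0)_{1\le i\le j}$ has Fisher information at most $Cj$. By Stam's inequality [St], its differential entropy satisfies $h\ge-Cj$. A log-concave density on $\mathbb R^j$ is bounded by $e^{j-h}$ [BM]. Multiplying by the volume $r^j/j!$ gives the first claim. For $j\ge N$ it follows from $x_j-x_0\ge j/2$. The gap is positive and log-concave with mean one, which gives the second claim.

(iii) Taylor's formula and Assumption 1.1 give $r^2w''(r)\le8w(r/2)\le Cw(r)+C(1+r)^{-\beta}$, and $w(r)\le Cr^{-C}$ near zero. Now use the energy bound and (ii). ∎

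We shall often use that a linear function of a log-concave vector has exponential tails on the scale of its standard deviation.

Next we bound the long-range part of $K$. Let $r_{ij}$ be the distance of $x_i$ and $x_j$ on the circle, and set $R_i(D):=\sum_{|j-i|\ge D}c_{ij}$, with distances of labels taken in $\mathbb Z_N$.

**Lemma 2.2.** *For $D\ge13$ and $\delta\ge1$,*
$$\|R_0(D)\|_{3/2}\le\frac CD,\qquad \Big\|\sum_jc_{0j}\min(1,r_{0j}/\delta)^2\Big\|_{3/2}\le\frac C\delta. \tag{2.2}$$
*Moreover, $\mathbb ER_0(D)\le C/D$ for all $D\ge1$, and $\hat c(k):=\sum_j\mathbb Ec_{0j}(1-\cos kj)\le C|k|$.*

*Proof.* We use a form of the third-moment sum rule [Pu]. Let the centre of mass be uniformly distributed, and let $f$ be a smooth function on the circle. Transport $\Psi$ unitarily by $x_i\mapsto x_i+tf(x_i)$. The resulting state $\Psi_t$ has energy
$$E(t)=\frac12\,\mathbb E\sum_i\frac1{(1+tf'(x_i))^2}\Big(\partial_i\Phi+\frac{tf''(x_i)}{2(1+tf'(x_i))}\Big)^2+\mathbb E\,U\big(x+tf(x)\big),$$
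where primes denote derivatives. Averaging over translations and using Lemma 2.1(iii), we get $E''(0)\le C\int(f'^2+f''^2)$. On the other hand, $E(t)-E(0)=\frac12\mathbb E|\nabla(\Psi_t/\Psi)|^2$. Thus $\mathbb E|\nabla Z|^2\le E''(0)$ for $Z:=\sum_i\big(f(x_i)\partial_i\Phi-\frac12f'(x_i)\big)$.

Choose $f\ge0$ equal to $0$ on $[-r/4,r/4]$ and to $1$ outside $[-r/2,r/2]$. If $|x_i|<r/4$, then $\partial_iZ=-\sum_jc_{ij}f(x_j)$. Hence $\tilde R(r):=\sum_{j:\,r_{0j}\ge r}c_{0j}$ satisfies
$$\|\tilde R(r)\|_2\le C(r^{-1}+r^{-2}).$$

We have $R_0(D)\le\tilde R(r_*)$ with $r_*:=\min(x_D-x_0,x_0-x_{-D})$. By Lemma 2.1(ii), $\mathbb P(r_*\le c2^{-l}D)\le2\cdot2^{-lD}$. Hölder's inequality gives $\|R_0(D)\|_{3/2}\le CD^{-1}\sum_{l\ge0}4^l2^{-lD/6}$, which is the first bound.

The second sum in (2.2) is at most $\tilde R(\delta)+4\sum_r(r/\delta)^2\tilde R(r)1_{\{\min(\eta_{-1},\eta_0)\le2r\}}$, where $r=2^{-l}\delta$. The indicator has $L^6$-norm at most $C\min(1,r^{1/6})$, and the second bound follows. The remaining claims follow from (2.2) and $\mathbb EK_{00}=2\mathbb E(\partial_0\Phi)^2$. ∎

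Let $x(t)$, $t\in\mathbb R$, be the diffusion generated by $-\mathcal L$, with $q^\circ$ stationary, and let $(\mathcal F_t)$ be its filtration. For a bounded, adapted, absolutely continuous process $v(t)\in\mathbb R^N$ put
$$e(v):=|\dot v|^2+U''(v,v).$$
Itô's formula and (2.1) show that
$$K(v,v)+\int^t\big(e(v)-|\dot v+Kv|^2\big)\,ds\quad\text{is a martingale.} \tag{2.3}$$

The next lemma says that $e$ is coercive uniformly in $\varepsilon$, even if the original interaction is zero. Let $b$ and $\gamma=-b'$ be the two-body functions of Lemma A.2, and set $\gamma_j:=\gamma(\eta_j)$. By that lemma and Lemma 2.1(ii), $\|1/\gamma_j\|_r\le C_r$ for every $r<\infty$.

**Lemma 2.3.** *For $v$ as above, and conditionally on $\mathcal F_0$,*
$$\mathbb E\int_0^\infty\sum_j\gamma_j^2(v_j')^2\,dt\le16\,\mathbb E\int_0^\infty e(v)\,dt .$$

*Proof.* The drift of $\eta_0$ is $b_*:=(\partial_0-\partial_1)\Phi$. By convexity of $w$, all other particles compress this gap, that is, $(\partial_1-\partial_0)U\ge2w'(\eta_0)$. So $\mathcal Lb_*\le-2w'(\eta_0)$ by (2.1). Since $b''+bb'=2w'$, we obtain $(\mathcal L+\gamma_0)(b_*-b(\eta_0))\le0$. Testing with the positive part of $b_*-b(\eta_0)$ yields $b_*\le b(\eta_0)$. As $\gamma$ is decreasing,
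$$-\mathcal L\gamma_0=\gamma''+b_*\gamma'\ge\gamma''+b\gamma'=\gamma_0^2-2a_{01}.$$
Hence, for a scalar process $u$, the drift of $\gamma_0u^2$ is at least $\frac12\gamma_0^2u^2-2a_{01}u^2-2\dot u^2$. If $u(T)=0$, this gives $\mathbb E\int_0^T\gamma_0^2u^2\le4\,\mathbb E\int_0^T(a_{01}u^2+\dot u^2)$. Apply this to each gap with $u=(1-t/T)v_j'$, sum over $j$, and let $T\to\infty$. ∎

### 2.2. Decay of a Green's function

A position measurement of strength $m>0$ has the outcome $Y=mq+\mathsf B(m)$, where $\mathsf B$ is an independent Brownian motion in $\mathbb R^N$. We include this noise in $\mathbb P$. Put
$$\mathcal H_m:=2\Phi+\tfrac m2|q|^2-\langle Y,q\rangle,\qquad\nabla^*V:=-\operatorname{div}V+\langle V,\nabla\mathcal H_m\rangle,$$
with derivatives taken at fixed $Y$. For functions of $(q^\circ,Y-mq)$, the expectation $\mathbb E$ is an average over $Y$ of expectations in the measures $\mathbb P_Y\propto e^{-\mathcal H_m}dq$.

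Given $Y$, run the stationary diffusion with generator $-\frac12\nabla^*\nabla$. For $m=0$ we use $x(t)$. In both cases $q^\circ$ has law $\mathbb P$ at each time. Along this diffusion, let $p_t(i,\cdot)$ solve $\dot p=-Kp$ with the unit vector $\mathbf e_i$ as initial value. The matrix $p_t$ is doubly stochastic. By reversibility it has the same law as its transpose.

The following is an anchored Nash estimate in the spirit of [MO].

**Lemma 2.4.** *For every $r<\infty$ there are $C$ and $\alpha\in\,]0,\frac12[$ such that, for all $m\ge0$,*
$$\|p_t(0,\cdot)^\circ\|_r\le Ct^{-1/2},$$
$$\|p_t(j,\cdot)-p_t(0,\cdot)\|_r+\|p_t(0,\cdot+j)-p_t(0,\cdot)\|_r\le Ct^{-1/2}\min(1,|j|/t)^\alpha .$$

*Proof.* For an arc $I$ of $\ell$ consecutive labels let $\operatorname{osc}_If:=\min_a\sum_{i\in I}(f_i-a)^2$. Let $v$ solve $\dot v=-Kv$, $v(0)=f$, along $x(t)$. By (2.3) and Lemma 2.3,
$$17K(f,f)\ge\mathbb E\Big[\int_0^\infty\sum_j\big(\dot v_j^2+\gamma_j^2(v_j')^2\big)dt\,\Big|\,\mathcal F_0\Big].$$
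Let $e_I$ be the part of this integral coming from $I\times[0,\ell]$, and let $k_I:=\ell^{-2}\int_0^\ell\sum_I\gamma_j^{-2}dt$. By Cauchy–Schwarz, $\min_{t\le\ell}\operatorname{osc}_Iv(t)\le\ell k_Ie_I$, and so $\operatorname{osc}_If\le2\ell(1+k_I)e_I$. Jensen's inequality now gives, for disjoint arcs,
$$K(f,f)\ge\sum_I\frac{\operatorname{osc}_If}{|I|\,\Theta_I},\qquad\Theta_I:=34\big(1+\mathbb E[k_I|\mathcal F_0]\big). \tag{2.4}$$
The function $\Theta_i:=\max_{I\ni i}\Theta_I$ of the configuration has bounded moments of all orders, by the maximal inequalities in time and in the label.

Take disjoint arcs $J$ of length at most $\ell$, and let $\lambda>0$. Bisect each $J$ repeatedly, stopping at an arc $I$ when $|I|\Theta_I\le\lambda$ or $|I|=1$. If $I\neq J$, then $3|I|\Theta_i>\lambda$ and $\ell\,\Theta_i>\lambda$ for all $i\in I$. Separating the means of $f$ on the arcs $I$, we obtain from (2.4)
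$$\sum_J\operatorname{osc}_Jf\le\lambda K(f,f)+\frac3\lambda\,\|f\|_{\ell^1}\sum_i|f_i|\,\Theta_i1_{\{\ell\Theta_i>\lambda\}}. \tag{2.5}$$

Apply this to $f=p_t(0,\cdot)^\circ$. Double stochasticity and shift invariance give $\mathbb E\sum_ip_t(0,i)\Theta_i^r=\mathbb E\Theta_0^r$, with $\Theta_i$ evaluated at time $t$. So $\Theta(t):=\sum_i|f_i|\Theta_i$ has bounded moments. With $J=\mathbb Z_N$ and the best $\lambda$, (2.5) gives $|f|^4\le24\,\Theta(t)K(f,f)$. Since $\frac d{dt}|f|^2=-2K(f,f)$, it follows that $|f|^2\le12t^{-2}\int_0^t\Theta(s)ds$. This is the first claim.

It implies $\mathbb E\int_t^{2t}K(f,f)\,ds\le C/t$. The quantity $|f(\cdot+j)-f|^2$ is bounded by a constant times boundedly many sums (2.5) with $\ell\le C|j|$. For $|j|\le t$, the choice $\lambda=\sqrt{|j|t}$ and the third moment of $\Theta_0$ give
$$\mathbb E\int_t^{2t}|p_s(0,\cdot+j)-p_s(0,\cdot)|^2ds\le C\sqrt{|j|/t}.$$
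By shift invariance and transposition, the integrand has the same mean as $|p_s(j,\cdot)-p_s(0,\cdot)|^2$, which decreases in $s$. This proves the second claim for $r=2$. Interpolation with the first claim gives all $r$. ∎

For $m>0$ define
$$G_i(j):=\frac12\int_0^\infty e^{-mt/2}\,\mathbb E\big[p_t(i,j)\,\big|\,q,Y\big]\,dt,\qquad u^f_i:=\langle G_i,f\rangle,$$
where $q$ is the initial point of the diffusion. Let $\mathcal A(u,V):=\mathbb E\big[\sum_i\nabla u_i\cdot\nabla V_i+\langle u,(2K+m)V\rangle\big]$. The derivative of the stochastic flow is $e^{-mt/2}p_t$. This gives the first two of the Helffer–Sjöstrand relations [HS, NS]
$$\nabla^*u^f=q(f)-\mathbb E_Yq(f),\qquad\mathcal A(u^f,V)=\mathbb E\langle f,V\rangle,\qquad\mathbb E(\nabla^*V)^2\le\mathcal A(V,V), \tag{2.6}$$
and the third follows by integration by parts.

Let $\chi_i$ be Lipschitz functions of $q^\circ$ with $\chi_if_i=0$ for all $i$. Then $\mathcal A(u^f,\chi^2u^f)=0$, and the IMS localisation formula gives
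$$\mathbb E\big(\nabla^*(\chi u^f)\big)^2\le\mathbb E\sum_i\Gamma_i(u_i^f)^2,\qquad\Gamma_i:=|\nabla\chi_i|^2+\sum_jc_{ij}(\chi_i-\chi_j)^2. \tag{2.7}$$

For $m\le1$ let $\xi$ be the power of two with $\xi\le1/m<2\xi$. For $m>1$ let $\xi:=1$.

**Lemma 2.5.** *For every $r<\infty$ there are $C,\alpha>0$ such that*
$$\|G_j-G_0\|_r^2+\|G_0(\cdot+j)-G_0\|_r^2\le\frac C{m^2\xi}\min(1,|j|/\xi)^\alpha, \tag{2.8}$$
$$\big\|G_01_{\{|\cdot|\ge D\}}\big\|_r^2\le\frac C{m^2\xi}(1+D/\xi)^{-\alpha}\qquad\text{for }\xi\le N,\ D\ge0. \tag{2.9}$$

*Proof.* For $m\le1$, integration of Lemma 2.4 gives (2.8), and (2.9) for $D=0$. For $m>1$ these bounds follow from $\sum_jG_0(j)=1/m$.

By (2.6) and Cauchy–Schwarz, $\mathbb E\langle f,u^f\rangle\ge|f|^4/\mathcal A(f,f)$. For plane waves this gives
$$\sum_j\mathbb EG_0(j)(1-\cos kj)\le\frac1m-\frac1{m+2\hat c(k)}\le\frac{C|k|}{m^2}.$$
Averaging over $|k|\le C/D$, we get $\mathbb E\sum_{|j|\ge D/2}G_0(j)\le C/(m^2D)$.

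Let $D\ge4\xi$ and $\ell:=\lceil\xi\sqrt{\xi/D}\,\rceil$. The average of $\ell$ consecutive translates of $G_0$ is pointwise at most $1/(m\ell)$. Its squared norm on $\{|j|\ge D\}$ therefore has mean at most $C/(m^3\ell D)$. Its distance from $G_0$ is bounded by (2.8). This proves (2.9) for $r=2$, and interpolation gives the rest. ∎

### 2.3. The sound mode

We now show that on most scales a long density wave has a single frequency. For $k\in\frac{2\pi}N\mathbb Z$ with $0<|k|\le\pi$, let $g^k_j:=N^{-1/2}e^{ikj}$. Let $\pi_k(d\omega)$ be $2\omega$ times the spectral measure of $\mathcal L$ in the vector $q(g^k)$. It is a probability measure, because $|\nabla q(g^k)|=1$.

For smooth deterministic $h(t)\in\mathbb C^N$ of compact support in time, let $Q:=-\int\sum_j\dot h_j(t)q_j(t)\,dt$. Then
$$\mathbb E|Q|^2=\langle h,Mh\rangle,\qquad M(k,\nu):=\int\frac{\nu^2}{\nu^2+\omega^2}\,\pi_k(d\omega), \tag{2.10}$$
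where $M$ acts as a Fourier multiplier and $M(0,\nu):=1$.

Call $v$ *admissible* if it is bounded, adapted and absolutely continuous, vanishes before some time $t_0$, and has finite energy $\mathcal E(v):=\mathbb E\int e(v)dt$. Let $\vartheta$ be the integrand in the Clark–Ocone formula for $Q$. Duhamel's formula gives $\mathbb E\int\langle h,\dot v\rangle=\mathbb E\int\langle\vartheta,\dot v+Kv\rangle$. If $v$ has compact support in time and vanishes outside an event $E\in\mathcal F_{t_0}$, then (2.3) yields
$$\Big|\mathbb E\int\langle h,\dot v\rangle dt\Big|^2\le\mathbb E\big[1_E|Q|^2\big]\,\mathcal E(v). \tag{2.11}$$
Solving $\dot v+Kv=\vartheta$ and letting $t_0\to-\infty$, we also get, for real $h$,
$$\mathbb EQ^2\le\sup_{v\text{ admissible}}\Big(2\,\mathbb E\int\langle h,\dot v\rangle dt-\mathcal E(v)\Big). \tag{2.12}$$

**Lemma 2.6.** *We have $\int\omega^{-2}d\pi_k\le Ck^{-2}$ and $\int\omega\,d\pi_k\le C|k|$. If $13|k|\le\delta\le1$, then $\int_{\omega>\delta^{-11}|k|}\omega\,d\pi_k\le C\delta|k|$.*

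*Proof.* Lemma 2.3 gives $\mathcal E(v)\ge c\int|\mathbb Ev'|^2dt$. So (2.12) implies $M\le C\nu^2/k^2$, which is the first bound. Write $g=g^k$. Since $\mathcal Lq(g)=\partial_g\Phi$, we have $\int\omega\,d\pi_k=2\|\partial_g\Phi\|_2^2=\hat c(k)$.

For the last bound put $D:=\delta/|k|$ and split $K=K_1+K_2$. Here $K_2$ keeps the bonds of length at least $D$ both of whose endpoints satisfy $R_i(D)\le\delta^{-5}|k|$. Then $\|K_2\|\le2\delta^{-5}|k|$, and Lemma 2.2 gives
$$\mathbb EK_1(g,g)\le Ck^2D+CD^{-3/2}(\delta^{-5}|k|)^{-1/2}\le C\delta|k| .$$
Let $\Omega:=\delta^{-11}|k|$, $\phi:=1_{\{\mathcal L>\Omega\}}\partial_g\Phi$ and $V:=\nabla\mathcal L^{-1}\phi$. Then $2\|\phi\|_2^2=\mathbb E\langle V,Kg\rangle$ and $\|V\|_2^2\le2\|\phi\|_2^2/\Omega$. Bochner's identity gives $\mathbb EK(V,V)\le2\|\phi\|_2^2$. Hence $\|\phi\|_2^2\le C\delta|k|+C\delta^{-10}k^2/\Omega\le C\delta|k|$. ∎

In particular, $\|q(g^k)\|_2^2\le C/|k|$. By log-concavity, for every $r<\infty$,
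$$\|q_j-q_0\|_r^2\le C\ln(2+|j|),\qquad\big\|q(f)-\langle Y,(m+|k|)^{-1}f\rangle\big\|_r^2\le C\langle f,(m+|k|)^{-1}f\rangle, \tag{2.13}$$
where $|k|$ acts as a Fourier multiplier.

We next introduce a subadditive quantity of the kind used in [AKM], restricted to adapted processes. Fix $\lambda\in\,]0,1]$ and add $\lambda\gamma_j^2$ to $a_{j,j+1}$. By Lemma 2.3, this increases $\mathcal E$ by a factor of at most $1+16\lambda$. For a square $\square=\{i,\dots,i+\ell\}\times[t,t+\ell]$ define, with the modified coefficients,
$$e_\square(v):=\frac1{\ell^2}\int_t^{t+\ell}\Big({\sum_j}'\dot v_j^2+\sum_{j<l}a_{jl}(v_j-v_l)^2\Big),\qquad\sigma_\square(v):=\frac1{\ell^2}\int_t^{t+\ell}(v_{i+\ell}-v_i).$$
The sums run over the labels of the square, and the prime gives weight $\frac12$ to the two end labels. Cauchy–Schwarz and the moments of $1/\gamma_j$ give
$$\|\sigma_\square(v)\|_{3/2}^2\le C_\lambda\,\mathbb Ee_\square(v). \tag{2.14}$$

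Let $v_\square$ maximise $\mathbb E[2\sigma_\square(v)-e_\square(v)]$ over adapted processes of finite energy. Let $s_\ell\le C_\lambda$ be the maximum, and put $\sigma_\square:=\sigma_\square(v_\square)$. We test the Euler–Lagrange equation with functions of time alone, and with $1_Ev_\square$ for $E\in\mathcal F_t$. This gives
$${\sum_j}'\dot v_{\square,j}=0,\qquad\mathbb E[e_\square(v_\square)|\mathcal F_t]=\mathbb E[\sigma_\square|\mathcal F_t],\qquad\mathbb E\sigma_\square=s_\ell . \tag{2.15}$$

Tile a square $\square'$ of side $\ell'\le N/2$ by squares $\square$ of side $\ell$, and write $\operatorname{av}$ for the average over the tiles. Expanding around their maximisers, we find
$$s_\ell-s_{\ell'}=\operatorname{av}\mathbb Ee_\square(v_{\square'}-v_\square)+\mathbb E\big[\text{terms of }e_{\square'}(v_{\square'})\text{ from bonds in no tile}\big]. \tag{2.16}$$
Set $\Delta_\lambda(\ell,\ell'):=s_\ell-s_{\ell'}+\operatorname{av}\mathbb E|\sigma_\square-\sigma_{\square'}|$.

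**Lemma 2.7.** *Fix $\lambda$, $p\in\mathbb N$ and $\delta>0$. The number of integers $i\in[p,i_0]$ with $\Delta_\lambda(2^{i-p},2^{i+p})>\delta$ is $o(i_0)$, uniformly in $N\ge2^{i_0+p+1}$.*

*Proof.* The non-negative differences (2.16) have a bounded sum over $i$. By (2.14), $\|\sigma_{\square'}-\operatorname{av}\sigma_\square\|_1\le C(s_\ell-s_{\ell'})^{1/2}$. Let $\phi(\sigma):=\sqrt{1+\sigma^2}$. By telescoping, the Jensen gaps $\mathbb E[\operatorname{av}\phi(\sigma_\square)-\phi(\operatorname{av}\sigma_\square)]$ have sum $O(\sqrt{i_0})$. The function $\phi$ is strictly convex, the number of tiles is fixed, and the $\sigma_\square$ are bounded in $L^{3/2}$. So a small Jensen gap forces $\operatorname{av}\mathbb E|\sigma_\square-\operatorname{av}\sigma_\square|$ to be small. ∎

We call a sequence of triples $(N,\varepsilon,\xi)$ *regular* if $\xi\to\infty$ through powers of two, $\xi/N\to0$, and $\Delta_\lambda(2^{-p}\xi,2^p\xi)\to0$ for all $p\in\mathbb N$ and $1/\lambda\in\mathbb N$.

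**Proposition 2.8.** *Every regular sequence has a subsequence for which there is $\mathsf c\in\,]0,\infty[$ with the following property. For all $g\in C_c^\infty(\mathbb R)$, with $g_j:=g(j/\xi)$,*
$$\big\|\partial_g\Phi-q(\mathsf c|k|g)\big\|_2\to0 .$$

*Proof.* Pass to a subsequence along which $M(k/\xi,\nu/\xi)$, extended as a step function of $k$, has a weak-$*$ limit $M_\infty$. Fix $\lambda$. Put $\ell:=2^{-p}\xi$ and $\ell':=2^p\xi$, where $p\to\infty$ so slowly that $\ell\to\infty$, $\ell'/N\to0$ and $16^p\Delta_\lambda(\ell,\ell')\to0$. We may assume $s_\ell\to\bar s$. With $M_s:=s\nu^2/(s\nu^2+k^2)$, we claim that
$$M_{\bar s}\le M_\infty\le(1+16\lambda)M_{\bar s}. \tag{2.17}$$

*Step 1: the upper bound.* For real $h,u\in C_c^\infty(\mathbb R^2)$, with variables $(y,t)$, put $h_j(t):=\xi^{-1}h(j/\xi,t/\xi)$ and $u_j(t):=u(j/\xi,t/\xi)$. Summation and integration by parts give
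$$\int\langle h,\dot v\rangle dt=\int\sum_j\big(\dot u_jv_j'+(h_j-u'_{j-1})\dot v_j\big)dt .$$
On each square of a tiling of side $\ell$, replace the two coefficients by constants $J_1,J_2$. The total error has mean $o(1)\mathcal E(v)^{1/2}$. Separating the spatial mean of $v$, we see that
$$\mathbb E\Big[2J_1\sigma_\square(v)+2J_2\,\ell^{-2}\!\int{\sum_j}'\dot v_j-e_\square(v)\Big]\le s_\ell J_1^2+J_2^2 .$$
So (2.12) gives $\langle h,M_\infty h\rangle\le(1+16\lambda)\int\big(\bar s(\partial_tu)^2+(h-\partial_yu)^2\big)$. The infimum of this integral over $u$ is $\langle h,M_{\bar s}h\rangle$.

*Step 2: a trial process.* Let $X:=v_{\square'}$, where $\square'$ has side $\ell'$ and is centred at the origin. Let $s:=\sigma_{\square_0}$ for a tile $\square_0$ in the bottom row. It is $\mathcal F_{t_0}$-measurable for $t_0:=-\ell'/4$. Fix $0<s_0<\bar s$ and let $E:=\{s\ge s_0\}$. By (2.14) and (2.15), $\liminf\mathbb P(E)>0$. By (2.14)–(2.16), uniformly over the tiles above $t_0$,
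$$\mathbb Ee_\square(X-v_\square)\to0,\qquad\|\sigma_\square(X)-s\|_1\to0,\qquad\big\|\mathbb E[e_\square(X)|\mathcal F_{t_0}]-s\big\|_1\to0 .$$
Bonds lying in no tile carry mean energy $o(\ell^2)$.

Fix a large integer $\Lambda$ and consider the box $|j|,|t|\le\Lambda\xi$. Within a tile, $X$ differs from its spatial mean by $O(\ell)$ on average. By (2.15), these means vary in time by $o(\xi)$. Their differences in space are given by the slopes $\sigma_\square(X)$, up to $O(\ell)$. We subtract from $X$ the mean over a central tile at time $-\Lambda\xi$, divide by $s$, and call the result $\hat X$. On $E$ it has three properties:

- $\hat X_j-j=o(\xi)$ in mean over the box;
- $\int\sum'_j\dot{\hat X}_j\,dt=o(\xi^2)$ in mean;
- its expected energy in the box is at most $4\Lambda^2\xi^2\big(\mathbb P(E)/s_0+o(1)\big)$.

Fix $k,\nu\ne0$ and a small $\delta>0$. Let $0\le\psi\le1$ be smooth, equal to $1$ for $|y|\le1-4\delta$ and to $0$ for $|y|\ge1-3\delta$. Put
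$$h_0(y,t):=\psi(y/\Lambda)\psi(t/\Lambda)e^{i(ky+\nu t)}.$$
By Markov's inequality there are labels $j_\pm$, with $\pm j_\pm/(\Lambda\xi)\in[1-2\delta,1-\delta]$, at which $\hat X_j-j=o(\xi)$ in mean and whose terms in the energy have mean $O(\Lambda\xi)$. Let $\zeta(t)\in[0,1]$ be a function of $\max_\pm|\hat X_{j_\pm}(t)-j_\pm|/(\delta\Lambda\xi)$ which is Lipschitz, equal to $1$ below $\frac14$, and equal to $0$ above $\frac12$. Define
$$v_j(t):=1_E\,\zeta(t)\,h_0\big(\hat X_j(t)/\xi,\,t/\xi\big)\quad\text{for }j_-\le j\le j_+,$$
and $v_j:=0$ otherwise. Then $v_{j_\pm}=0$, and $v_j(t)-1_Eh_0(j/\xi,t/\xi)\to0$ in mean. Each derivative of $\psi$ or $\zeta$ gains a factor $1/\Lambda$. The three properties of $\hat X$ therefore bound the energy of $v$ between $j_-$ and $j_+$ by
$$4\Lambda^2\,\mathbb P(E)\,(\nu^2+k^2/s_0)+O(\Lambda)+o(1). \tag{2.18}$$

It remains to consider bonds with $i<j_+<j$, and likewise at $j_-$. Choose $J$ with $\xi^{1/\beta}\ll J\ll\xi$. If $j\le j_++J$, we use $a_{ij}\le a_{ij_+}$ and $v_j=v_{j_+}$. These bonds contribute $O(J/\xi)$. The others contribute $O(\xi J^{-\beta})$ by Lemma 2.1(iii). So (2.18) bounds $\mathcal E(v)$.

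Take $h:=\partial_yh_0/(ik)$, discretised as in Step 1 but with a difference quotient, so that $\sum_jh_j(t)=0$. Then (2.11) gives
$$\liminf\ \mathbb E\big[|Q|^2\,\big|\,E\big]\ge\big(M_{s_0}(k,\nu)-C\delta-O(1/\Lambda)\big)\int|h_0|^2 . \tag{2.19}$$

*Step 3: removing the conditioning.* By Lemma 2.6 and log-concavity, $Q$ has bounded moments. For $t\le t_0$, the gradient of $Q$ with respect to $x(t)$ has $L^4$-norm at most $C|t|^{-1/2}(\xi/|t|)^\alpha$. This follows from $\sum_jh_j=0$ and Lemma 2.4 for the transposed kernel. The Clark–Ocone formula for $|Q|^2$ gives
$$\operatorname{Var}\mathbb E\big[|Q|^2\,\big|\,\mathcal F_{t_0}\big]\le C\int_{-\infty}^{t_0}\Big(\frac\xi{|t|}\Big)^{2\alpha}\frac{dt}{|t|}\to0 .$$
Hence the left-hand side of (2.19) equals $\langle h,M_\infty h\rangle$. Let $\Lambda\to\infty$ at a Lebesgue point $(k,\nu)$ of $M_\infty$. Then let $\delta\to0$ and $s_0\to\bar s$. This proves (2.17).

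*Step 4: conclusion.* Letting $\lambda\to0$, we find $M_\infty=\nu^2/(\nu^2+\mathsf c^2k^2)$ for some $\mathsf c\in[0,\infty]$. Lemma 2.6 excludes $0$ and $\infty$. By uniqueness of the Stieltjes transform, the rescaled measures $dk\,\pi_k(d\omega)$ converge to $dk\,\delta_{\mathsf c|k|}(d\omega)$. Finally,
$$\|\partial_g\Phi-q(\mathsf c|k|g)\|_2^2=\sum_{k\ne0}|\langle g^k,g\rangle|^2\int\frac{(\omega-\mathsf c|k|)^2}{2\omega}\,\pi_k(d\omega).$$
Lemma 2.6 supplies uniform integrability at $\omega=0$ and at $\omega=\infty$. So this expression tends to zero. ∎

### 2.4. The entropy as the integral of a rate

From now on we label the particles so that
$$x_0<0<x_1<\dots<x_n<L<x_{n+1}<\dots<x_N<N .$$
We call $0,1,n,n+1$ the *pins*, and we put $A:=\{2,\dots,n-1\}$ and $B:=\{n+2,\dots,N-1\}$. Let $d_j$ be the distance from the label $j$ to the pins.

Let $\mathbb P_0$ be the law of this configuration and of the measurement noise, conditioned on $|n-L|\le L/4$. The gap containing a given point is size-biased. So the law of the gaps and the noise, seen from label $0$ or from label $n$, has density at most $2\eta_0$ with respect to $\mathbb P$ when $L$ is large. By Hölder's inequality, our $L^r$-bounds remain valid under $\mathbb P_0$ when labels are counted from a cut. In (2.2) the exponent $3/2$ becomes $4/3$.

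Let $\mathcal I_m$ be generated by $n$, the positions of the pins and $Y$. Let $\Psi_m\propto e^{-\mathcal H_m/2}$ be the square root of the conditional density of $(x_A,x_B)$ given $\mathcal I_m$. Its domain is a product of two simplices. Let $\Sigma(m)$ be the $\mathbb P_0$-mean of its entanglement entropy between $A$ and $B$.

**Lemma 2.9.** *We have $S_N(L)=(1+o(1))\Sigma(0)+O(\ln\ln L)$. The reduced state of a particle with $d_j\le C$ has bounded mean entropy in $\Psi_0$.*

*Proof.* By (2.13) and log-concavity, the probability of $|n-L|>t$ is at most $C\exp(-ct/\sqrt{\ln(L+t)})$. So the law $(P_n)$ of $n$ has Shannon entropy $O(\ln\ln L)$, and
$$\sum_nP_n^{1/2}\le C\sqrt{\ln L}. \tag{2.20}$$
The entropy $S_N(L)$ is this Shannon entropy plus the mean entanglement entropy of the sectors of fixed $n$. The kinetic energy in $]0,L[$ is at most $CL$. By Lemma A.3(i) with $\tau=L^{-2}$, the sectors with $|n-L|>L/4$ contribute $o(1)$.

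In the other sectors, extend the wave function by zero, so that each label becomes a tensor factor. By concavity, Lemma 2.1 and Lemma A.3(ii), each factor with $d_j\le C$ has bounded mean entropy. Measuring the pins does not increase it.

Let $S_{\rm pin}$ be the sum of the entropies of the four pins. Removing the two inner pins from the subsystem changes its entropy by at most $S_{\rm pin}$. Measuring all pins then lowers the mean entropy of $A$ by at most their mutual information with $A$, which is at most $2S_{\rm pin}$. ∎

Let $\Psi$ be any real unit vector in $L^2(dx_A)\otimes L^2(dx_B)$. Let $\mathsf P_A$ be the projection onto the closure of $\{O\Psi\}$, where $O$ runs over the bounded real symmetric operators on the first factor. Define $\mathsf P_B$ likewise. For a bounded real function $F(x_B)$ put $\tilde F:=(F-\langle\Psi,F\Psi\rangle)\Psi$ and
$$\mathcal V(F):=\|\tilde F\|^2,\qquad\mathcal D(F):=\|\mathsf P_A\tilde F\|^2,\qquad\mathcal C(F):=\big\langle\tilde F,\varphi(\mathsf P_B\mathsf P_A\mathsf P_B)\tilde F\big\rangle,$$
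where $\varphi(t):=t\operatorname{artanh}(\sqrt{1-t})/\sqrt{1-t}$. For functions of $x_A$ we exchange the roles of $A$ and $B$. The function $\varphi$ is continuous on $[0,1]$, and $0\le\varphi(t)\le\min(1,C_\theta t^\theta)$ for $0<\theta<1$. Hence
$$\mathcal C\le\mathcal V,\qquad\mathcal C\le C_\theta\,\mathcal D^\theta\mathcal V^{1-\theta}. \tag{2.21}$$

Lemma A.1 gives the formula on which the proof rests:
$$\Sigma(m_0)=\int_{m_0}^\infty\kappa(m)\,\frac{dm}m,\qquad\kappa(m):=\frac m2\,\mathbb E_0\sum_{j\in A\cup B}\mathcal C(q_j), \tag{2.22}$$
where $\mathcal C$ is evaluated in $\Psi_m$. Since $\mathcal C$ is a quadratic form, the sum may be computed in any orthonormal bases of $\mathbb R^A$ and $\mathbb R^B$.

The next lemma bounds $\mathcal D$ by classical quantities. Let $\psi_{x_B}$ be the normalised section of $\Psi_m$ at $x_B$. For $j\in B$ set
$$W_j:=\sum_{i\in A}c_{ij}\min\Big(1,\frac2m\sum_{l\in B}c_{il}\Big),\qquad\overline W_j:=\mathbb E_0[W_j\,|\,\mathcal I_m,x_B],$$
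where the minimum is $1$ if $m=0$. We allow the law $\mathbb Q$ of $(x_A,x_B)$ to be any Gaussian tilt of $\Psi_m^2$, and $\nabla^*$ then denotes the adjoint of the gradient for $\mathbb Q$. In this case $\mathcal D(F)$ refers to the function $\mathbb E_{\mathbb Q}[F|x_B]$ and to the state with sections $\psi_{x_B}$ and the $x_B$-marginal of $\mathbb Q$.

**Lemma 2.10.** *If $V$ is a bounded vector field in the variables $(x_A,x_B)$ with $\nabla^*V\in L^2(\mathbb Q)$, then*
$$\mathcal D(F)\le2\operatorname{Var}_{\mathbb Q}(F-\nabla^*V)+4\,\mathbb E_{\mathbb Q}\sum_{j\in B}\overline W_jV_j^2 .$$

*Proof.* Let $\mathbb E_{\mathbb Q}\|O\psi_{x_B}\|^2\le1$ and put $o(x_B):=\langle\psi_{x_B},O\psi_{x_B}\rangle$. Then $\mathcal D(F)^{1/2}$ is the supremum over such $O$ of
$$\operatorname{Cov}(F,o)=\operatorname{Cov}(F-\nabla^*V,o)+\mathbb E_{\mathbb Q}\,\partial_uo,\qquad u:=\mathbb E_{\mathbb Q}[V1_B\,|\,x_B].$$
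We have $\mathbb E_{\mathbb Q}o^2\le1$ and $|\partial_uo|\le2\|O\psi_{x_B}\|\,\|\partial_u\psi_{x_B}\|$. The quantity $4\|\partial_u\psi_{x_B}\|^2$ is the variance of $\partial_u\mathcal H_m$ in $\psi_{x_B}^2$. The Hessian of $\mathcal H_m$ in $x_A$ dominates the diagonal matrix with entries $m+2\sum_{l\in B}c_{il}$. By the Brascamp–Lieb inequality [BL], the variance is at most the mean of
$$\sum_{i\in A}\frac{4\big(\sum_{j\in B}c_{ij}u_j\big)^2}{m+2\sum_{l\in B}c_{il}}\le2\sum_{j\in B}W_ju_j^2 .$$
Cauchy–Schwarz and Jensen's inequality finish the proof. ∎

### 2.5. Uniform bounds on the rate

We apply Lemma 2.10 to $u^f$, cut off near the pins. For an integer $30\le\delta<N/4$ define
$$\chi_j:=1\ \text{ for }|j|\le\delta,\qquad\chi_j:=\frac{x_{\pm2\delta}-x_j}{x_{\pm2\delta}-x_{\pm\delta}}\ \text{ for }\delta\le\pm j\le2\delta,\qquad\chi_j:=0\ \text{ otherwise.}$$
By Lemma 2.1(ii), $\delta/|x_{\pm2\delta}-x_{\pm\delta}|$ is bounded in $L^{24}$. For $|j|\ge4\delta$ we have $\Gamma_j\le\sum_{|i|\le2\delta}c_{ij}$. So Lemma 2.2 gives
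$$\|\Gamma_j\|_{4/3}\le\frac C{\delta+|j|},\qquad\mathbb E\sum_{|j|\ge D}\Gamma_j\le\frac{C\delta}D\quad(D\ge\delta). \tag{2.23}$$

The weights $W_j$ with $d_j\ge\delta-1$ behave similarly under $\mathbb P_0$. Indeed, $W_j\le R_j(d_j)$ has $L^{4/3}$-norm at most $C/d_j$. Hölder's inequality and $\|\min(1,Z)\|_4\le\|Z\|_{4/3}^{1/3}$ give
$$\mathbb E_0\sum_{d_j\ge D}W_j\le\mathbb E_0\sum_{i\in A}\min\big(1,4\xi R_i(d_i)\big)R_i(d_i+D)\le C\sum_{d\ge1}\frac{(\xi/d)^{1/3}}{d+D}\le C\Big(\frac\xi D\Big)^{1/3}.$$
Both bounds pass to $\overline W_j$ by Jensen's inequality.

Let $\delta\le30\xi$, let $T_j$ be either $\Gamma_j$ or $\overline W_j1_{\{d_j\ge\delta-1\}}$, and count labels from the nearer cut. On each dyadic shell we interpolate between $L^1$ and $L^{4/3}$. For arbitrary random variables $Z_j$ this gives
$$\mathbb E\sum_jT_jZ_j^2\le C\sum_{D=\delta,2\delta,4\delta,\dots}\min(1,\xi/D)^{1/6}\max_{|j|\le D}\|Z_j\|_{16}^2, \tag{2.24}$$
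with $\mathbb P_0$ in place of $\mathbb P$ in the case of $\overline W$.

We now choose the bases. If $m>1$, we use unit vectors and give them scale $\ell=1$. If $m\le1$, we tile each of $A$ and $B$ by blocks of $\xi$ labels, equally many from both ends. This leaves a middle block of fewer than $2\xi$ labels. On each block we use the Haar basis obtained by repeated bisection. The normalised indicator of a block has scale $\xi$. The mean-zero vector attached to an arc $I$ has the dyadic scale $\ell$ with $\ell\le|I|<2\ell$.

For dyadic $\ell\le\xi\le D$, let $\mathcal B(\ell,D)$ consist of the vectors of scale $\ell$ whose distance from the pins lies in $[D,2D[$. For $D=\xi$ we include all smaller distances. This family has $O(D/\ell)$ members.

**Lemma 2.11.** *Fix $\varkappa>0$. If $1\le1/m\le L\ln^\varkappa L$, then*
$$m\,\mathbb E_0\sum_{f\in\mathcal B(\ell,D)}\mathcal C(q(f))\le C\Big(\frac\ell D\Big)^\alpha\Big(1+\sqrt{\ln L}\;1_{\{D\ge cL\}}\Big). \tag{2.25}$$
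*Moreover, $\Sigma(1)\le C$.*

*Proof.* Let $\eta_*:=1+\eta_0+\eta_n$. It is $\mathcal I_m$-measurable and has bounded moments. By (2.13), a basis vector of scale $\ell$ satisfies
$$\mathbb E_0\big[\eta_*^r\,\mathcal V(q(f))\big]\le C_r\min(\ell,1/m). \tag{2.26}$$
Vectors in a middle block depend on $n$. For them, Cauchy–Schwarz and (2.20) give (2.26) with an additional factor $\sqrt{\ln L}$. They occur only if $D\ge cL$.

Let $m\le1$ and $\delta:=\max(30,\min(\ell,\lfloor L/10\rfloor))$. At scale $\ell$, only boundedly many vectors come within distance $2\delta+2$ of the pins. For these, and for the family with $\ell=D=\xi$, the bound $\mathcal C\le\mathcal V$ suffices.

For the other vectors, let $\chi$ and $\tilde\chi$ be the cut-offs centred at $0$ and at $n$. Their supports are disjoint. The field $V:=(1-\chi-\tilde\chi)u^f$ vanishes at the pins. By (2.6), $q(f)-\nabla^*V$ equals $\nabla^*(\chi u^f)+\nabla^*(\tilde\chi u^f)$, up to a function of $Y$. Thus Lemma 2.10 bounds $\mathcal D(q(f))$ by conditional means of squares of linear functions of $f$.

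For any $\Xi\in\mathbb R^N$, Bessel's inequality gives
$$\sum_f\langle f,\Xi\rangle^2\le\frac C\ell\sum_{|z-z'|\le2\ell}(\Xi_z-\Xi_{z'})^2\quad(\ell<\xi),\qquad\sum_f\langle f,\Xi\rangle^2\le\sum_{|z|\ge D}\Xi_z^2\quad(D>\xi).$$
Here labels are counted from either cut, and $z,z'$ may be restricted to lie outside the support of its cut-off. The right-hand sides do not depend on $n$. After division by $\eta_*$, we may therefore replace $\mathbb P_0$ by $\mathbb P$ in the terms containing $\nabla^*$, and apply (2.7).

All resulting terms have the form (2.24), where $Z_j^2$ is one of the two right-hand sides with $\Xi=G_j$. By (2.8), the first choice gives $\|Z_j\|_{16}^2\le C(m^2\xi)^{-1}(\ell/\xi)^\alpha$. By (2.9), the second gives $C(m^2\xi)^{-1}(\xi/D)^\alpha$ for $|j|\le D/2$, and $C(m^2\xi)^{-1}$ for all $j$. Taking the geometric mean of the two estimates, we obtain
$$\mathbb E_0\Big[\eta_*^{-1}\sum_f\mathcal D(q(f))\Big]\le\frac C{m^2\xi}\Big(\frac\ell D\Big)^\alpha\big(1+\ln_+(\xi/L)\big). \tag{2.27}$$
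Now combine (2.21), (2.26) and (2.27) by Hölder's inequality. Apart from the logarithms, the left-hand side of (2.25) is at most $C(\ell/D)^{\alpha\theta}(D/\xi)^{1-\theta}$. Choosing $\theta$ close to $1$ proves (2.25).

For $m>1$, the same argument with $\delta=30$ bounds the contribution to $\kappa(m)$ of the labels with $d_j>62$ by $Cm^{-\theta}$. For each remaining label $j$, apply Lemma A.1 to the bipartition into $\{j\}$ and all other labels. By the monotonicity stated there, $\frac12\int_0^\infty\mathbb E_0\mathcal C(q_j)\,dm$ is at most the mean entropy of particle $j$. This is bounded by Lemma 2.9. ∎

Very weak measurements need a separate argument, because $N$ may be arbitrarily large compared with $L$.

**Lemma 2.12.** *There is $\varkappa\ge1$ such that $\Sigma(0)-\Sigma(m_0)\le C\ln\ln L$ for $m_0:=1/(L\ln^\varkappa L)$.*

*Proof.* We measure first $B$ and then $A$. By $\mathcal C\le\mathcal V$ and (2.13), the second step costs at most $Cm_0L\ln L\le C$. If $N\le20L$, so does the first.

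Let $N>20L$. The first step replaces $\mathbb E_0[\rho\,|\,\mathcal I_0]$ by $\mathbb E_0[\rho\,|\,\mathcal I_0,Y_B]$, where $\rho:=|\psi_{x_B}\rangle\langle\psi_{x_B}|$ is built from $\Psi_0$. By concavity, the loss of entropy only grows if we condition this same $\rho$ on all of $Y$. We reveal first $Y^\circ$ and then $\bar Y$, and use Lemma A.1(i).

In Lemma 2.10 we now have the weights for $m=0$. We use a single cut-off $\chi$ with $\delta=\lceil2L\rceil$, which equals $1$ on $A$ and on the pins. The weights $\overline W_j1_{\{|j|>\delta\}}$ satisfy (2.23). So (2.24) holds with $L$ in place of $\xi$.

*Revealing $Y^\circ$.* At strength $m\le m_0$, the rate of loss is $\frac12\mathbb E_0\sum_z\mathcal C(q_z^\circ)$. The conditional density is now invariant under translations, apart from the pinning. Its divergence $\nabla^*$ therefore annihilates $\phi\,(1,\dots,1)$ for every translation-invariant function $\phi$. So both $u_j:=G_j(z)$ and $\tilde u_j:=G_j(z)-G_0(z)$ have divergence $q_z^\circ$, up to a function of $Y^\circ$. The last inequality in (2.6) still holds.

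For the sources with $|z|\ge D\ge\xi$ we take $V=(1-\chi)u$. As in (2.27), this gives $\mathbb E_0[\eta_*^{-1}\sum_{|z|\ge D}\mathcal D(q_z^\circ)]\le C\xi(\xi/D)^\alpha$.

For all sources together we take $V=(1-\chi)\tilde u$. By shift invariance, the $\mathcal A$-energy of $u^\circ$ at one label, summed over $z$, equals $\mathbb E\operatorname{Var}_Y(q_0^\circ)$. By (2.13) this is at most $C\ln\xi$. The Leibniz rule gives
$$\sum_z\mathcal A(\chi\tilde u,\chi\tilde u)\le CL\ln\xi+C\,\mathbb E\sum_j\Gamma_j|G_j-G_0|^2 .$$
With (2.8) and (2.24) we obtain $\mathbb E_0[\eta_*^{-1}\sum_z\mathcal D(q_z^\circ)]\le C\xi(L/\xi)^\alpha\ln\xi$.

By (2.13), each $\mathcal V(q_z^\circ)$ has weighted mean at most $C\ln\xi$. We combine these bounds on dyadic shells of $z$, as in Lemma 2.11. The rate of loss is then at most $Cm^{-1}(L/\xi)^\alpha\ln\xi$. Its integral over $m\le m_0$ is bounded if $\varkappa\alpha\ge1$.

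*Revealing $\bar Y$.* This is a measurement of $\bar q$ whose strength $\tau$ grows from $0$ to $m_0N$. Now $\nabla^*(1,\dots,1)=\tau\bar q$, up to a function of the outcomes. Take $V=(1-\chi)/\tau$. By (2.23),
$$\mathbb E(\nabla^*\chi)^2\le C\,\mathbb E\sum_j\Gamma_j+Cm_0L\le C .$$
So $\mathbb E_0[\eta_*^{-1}\mathcal D(\bar q)]\le C\tau^{-2}$. Since $\bar q=q_0-q_0^\circ$ and $q_0$ is known, $\mathcal V(\bar q)$ has weighted mean at most $C\min(\ln L,1/\tau)$. By (2.21), the loss is at most
$$C\int_0^\infty\min(\ln L,\tau^{-1},\tau^{-3/2})\,d\tau\le C\ln\ln L .\qquad∎$$

### 2.6. The limit of the rate

Let $\omega$ be the Fourier multiplier $1+|k|$ on the line, and let $\mathfrak h$ be the completion of the real space $L^2(\mathbb R)$ in the norm $\langle f,\omega^{-1}f\rangle^{1/2}$. Let $\Pi_\pm$ be the projections in $\mathfrak h$ onto the closures of $C_c^\infty(\mathbb R_\pm)$, where $\mathbb R_\pm$ are the open half-lines. We define
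$$\kappa_*:=2\sum_f\big\langle f,\varphi(\Pi_+\Pi_-\Pi_+)f\big\rangle_{\mathfrak h}, \tag{2.28}$$
where $f$ runs through an orthonormal basis of $L^2(\mathbb R_+)$. By dilation, this number does not change if $\omega$ is replaced by $1+a|k|$ with $a>0$.

**Proposition 2.13.** *Fix $\delta>0$. Consider a sequence $(N,\varepsilon,L,m)$ such that $\xi\le L^{1-\delta}$ and $(N,\varepsilon,\xi)$ is regular. Then $\kappa(m)\to\kappa_*$, and $\kappa_*<\infty$.*

*Proof.* It suffices to consider a subsequence on which Proposition 2.8 holds and $m\xi\to\mu\in[\frac12,1]$. In this proof we define $\mathfrak h$ and $\Pi_\pm$ with $\omega:=\mu+2\mathsf c|k|$.

We work near the cut at $0$, where positive labels belong to $A$. We restrict $\mathbb P_0$ to the $\mathcal I_m$-measurable event $\{\eta_0\le T\}$. Here $T\to\infty$ so slowly that the convergence in Proposition 2.8 also holds in $L^2(\mathbb P_0)$ on this event. By (2.26), its complement is negligible. Multiplication by $\Psi_m$ lets $\mathsf P_A$ and $\mathsf P_B$ act on $L^2(\mathbb P_0)$, fibre by fibre.

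For $f\in L^2(\mathbb R)$ let $f^\xi_j:=\int_{(j-1)/\xi}^{j/\xi}f$ for $|j|<N/2$, and put $Jf:=q(f^\xi)-\mathbb E_0[q(f^\xi)|\mathcal I_m]$. By (2.13),
$$\limsup\|Jf\|\le C\|f\|_{\mathfrak h}.$$

Let $g\in C_c^\infty(\mathbb R\setminus\{0\})$, and regard $g_j=g(j/\xi)$ as a constant vector field. It eventually vanishes at the pins. So $\nabla^*g=2\partial_g\Phi+mq(g)-\langle Y,g\rangle$ has conditional mean zero. The vectors $(m+2\mathsf c|k|)g$ and $(\omega g)^\xi$ differ by $o(\xi^{-1/2})$ in $\ell^2$. Hence Proposition 2.8 gives
$$\|\nabla^*g-J(\omega g)\|\to0. \tag{2.29}$$
Integration by parts gives $\langle\nabla^*g,Jf\rangle\to\int gf=\langle\omega g,f\rangle_{\mathfrak h}$. The functions $\omega g$ are dense in $\mathfrak h$, since $C_c^\infty(\mathbb R\setminus\{0\})$ is dense in $H^{1/2}(\mathbb R)$. Thus $\langle Jf_1,Jf_2\rangle\to\langle f_1,f_2\rangle_{\mathfrak h}$ for all $f_1,f_2$.

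The spaces $C_c^\infty(\mathbb R_+)$ and $\omega C_c^\infty(\mathbb R_-)$ are orthogonal in $\mathfrak h$, and their sum is dense. Indeed, if $f$ is orthogonal to the first space, then $\omega^{-1}f\in H^{1/2}$ is supported in $]-\infty,0]$. It is therefore a limit of functions in $C_c^\infty(\mathbb R_-)$.

For $f\in C_c^\infty(\mathbb R_+)$ we have $\mathsf P_AJf=Jf$. For $g\in C_c^\infty(\mathbb R_-)$ we have $\mathsf P_A\nabla^*g=0$, because $(\nabla^*g)\Psi_m=-2\partial_g\Psi_m$ and $\partial_g$ is an antisymmetric operator on the factor $B$. With (2.29) it follows that
$$\limsup\|\mathsf P_AJf-Jf_1\|\le\|\Pi_+f-f_1\|_{\mathfrak h}\qquad\text{for all }f,f_1\in L^2(\mathbb R).$$
The same holds for $\mathsf P_B$ and $\Pi_-$. We iterate these relations and approximate $\varphi$ uniformly by polynomials. This gives
$$\mathbb E_0\,\mathcal C(q(f^\xi))\to\big\langle f,\varphi(\Pi_+\Pi_-\Pi_+)f\big\rangle_{\mathfrak h}\qquad\text{for }f\in L^2(\mathbb R_+).$$

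For fixed $\ell/\xi$ and $D/\xi$, the vectors of $\mathcal B(\ell,D)$ on this side of the cut equal $\sqrt\xi f^\xi+o(1)$, with $f$ in the Haar basis of $L^2(\mathbb R_+)$. By (2.25), the families with $D/\ell$ large contribute uniformly little. The same analysis applies on both sides of both cuts. Hence $\kappa(m)$ converges to $2\mu\sum_f\langle f,\varphi(\Pi_+\Pi_-\Pi_+)f\rangle_{\mathfrak h}<\infty$. Since $\mu\omega^{-1}=(1+2\mathsf c|k|/\mu)^{-1}$, this number is $\kappa_*$. ∎

*Proof of Theorem 1.3.* Fix $\delta>0$. Summing (2.25) gives $\kappa(m)\le C+C\sqrt{\ln L}\min(1,\xi/L)^\alpha$ for $m_0\le m\le1$. By (2.22) and Lemmas 2.11 and 2.12,
$$\Sigma(0)=\int_{L^{-1+\delta}}^{L^{-\delta}}\kappa(m)\,\frac{dm}m+O(\delta\ln L)+o(\ln L),$$
and the integrand is bounded.

There is an integer $p_0$ with the following property. If $L\ge p_0$, if $m$ lies in the range of integration, and if $\Delta_\lambda(2^{-p}\xi,2^p\xi)\le1/p_0$ for all integers $p,1/\lambda\le p_0$, then $|\kappa(m)-\kappa_*|\le\delta$. Otherwise there would be a regular sequence contradicting Proposition 2.13. By Lemma 2.7, the last condition fails for only $o(\ln L)$ dyadic values of $\xi$. Since $\delta$ is arbitrary, Lemma 2.9 yields
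$$S_N(L)=(\kappa_*+o(1))\ln L, \tag{2.30}$$
uniformly in $N\ge2L$ and $\varepsilon\in\,]0,1]$.

Now let $\varepsilon\to0$ at fixed $N$ and $L$. The ground-state energies converge, since the forms converge on a common core. The ground states therefore converge in $L^2$, with bounded kinetic energy. By Lemma A.3(i) the entropies converge. So (2.30) holds for every $w$ satisfying Assumption 1.1.

In particular it holds for $w=0$. In this case the reduced state converges, as $N\to\infty$, to that of the infinite free Fermi gas, and Lemma A.3(i) applies again. Comparison with (1.1) gives $\kappa_*=\frac13$. ∎

## Appendix A. Auxiliary results

For a density matrix $\rho$ with eigenvalues $p_a$, and a symmetric operator $\sigma$ on its support, put
$$\|\sigma\|_\rho^2:=\sum_{a,b}\sigma_{ab}^2\,\frac{\ln p_a-\ln p_b}{p_a-p_b}.$$
This is the Bogoliubov–Kubo–Mori metric. It does not increase under partial traces [Pe].

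**Lemma A.1.** (i) *Let $q$ be a bounded random vector and $\rho$ a random density matrix with $S(\mathbb E\rho)<\infty$. Let $Y(m)=mq+\mathsf B(m)$, $\rho_m:=\mathbb E[\rho\,|\,Y(m)]$ and $\sigma_j:=\operatorname{Cov}(\rho,q_j\,|\,Y(m))$. Then*
$$S(\rho_0)-\mathbb ES(\rho_{m_1})=\frac12\int_0^{m_1}\mathbb E\sum_j\|\sigma_j\|^2_{\rho_m}\,dm .$$

(ii) *Let $\Psi$ be a real bipartite unit vector and $\rho=|\psi_{x_B}\rangle\langle\psi_{x_B}|$. Then $\|\operatorname{Cov}(\rho,F)\|^2_{\mathbb E\rho}=\mathcal C(F)$ for bounded $F(x_B)$. In particular, $\mathcal C(F)$ does not decrease when variables on which $F$ does not depend are moved from $B$ to $A$.*

(iii) *Formula (2.22) holds for every bipartition of the coordinates of a real wave function with bounded support and finite entanglement entropy.*

*Proof.* (i) The filtering equation reads $d\rho_m=\sum_j\sigma_j\,d\tilde{\mathsf B}_j$, with a Brownian motion $\tilde{\mathsf B}$. Apply Itô's formula to $\operatorname{tr}[\delta\ln\delta-(\rho_m+\delta)\ln(\rho_m+\delta)]$. This gives the claim with $p_a+\delta$ in place of $p_a$. Let $\delta\to0$, using dominated convergence on the left and monotone convergence on the right.

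(ii) Assume that $F$ has mean zero, and write $\Psi=\sum_a\sqrt{p_a}\,e_a\otimes f_a$. Then $\sigma_{ab}=\sqrt{p_ap_b}\,F_{ab}$, so that
$$\|\sigma\|^2=\sum_{a,b}F_{ab}^2\,\phi(p_a,p_b),\qquad\phi(p,p'):=pp'\,\frac{\ln p-\ln p'}{p-p'}. \tag{A.1}$$
For $a\neq b$, consider the plane spanned by $e_a\otimes f_b$ and $e_b\otimes f_a$. There $\mathsf P_B$ and $\mathsf P_A$ project onto $(\sqrt{p_a},\sqrt{p_b})$ and $(\sqrt{p_b},\sqrt{p_a})$. The squared cosine of their angle is $t=4p_ap_b/(p_a+p_b)^2$, and $\tilde F$ has squared norm $(p_a+p_b)F_{ab}^2$ in this plane. One checks that $(p_a+p_b)\varphi(t)=2\phi(p_a,p_b)$. The diagonal terms have $t=1$, and the terms with $p_b=0$ have $t=0$.

(iii) Measure $A$ and $B$ with separate strengths $m_A$ and $m_B$. By (i) and (ii), the mean entropy has the partial derivatives $-\frac12\mathbb E\sum_{j\in A}\mathcal C(q_j)$ and $-\frac12\mathbb E\sum_{j\in B}\mathcal C(q_j)$. They are continuous, because (A.1) is continuous in $\Psi$. Indeed, the terms with $\min(p_a,p_b)\le\delta$ sum to at most $2\|F\|_\infty^2\sum_a\phi(p_a,\min(p_a,\delta))$, which is small uniformly on compact sets of states. So we may integrate along $m_A=m_B$.

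As $m_B\to\infty$ with $m_A=0$, we have $\rho_m\to\rho$ almost surely. The loss of entropy is the mean relative entropy of $\rho_m$ with respect to $\rho_0$. By lower semicontinuity it tends to $S(\rho_0)$. Measuring $A$ as well only lowers the mean entropy, which therefore tends to zero. ∎

The next lemma concerns the regularised potential $w\ge\varepsilon r^{-4}$. Let $\psi$ be the positive increasing solution of $\psi''=w\psi$ with $\psi(0+)=0$. By comparison with $re^{-\sqrt\varepsilon/r}$, it vanishes to infinite order at zero.

**Lemma A.2.** *The functions $b:=2\psi'/\psi$ and $\gamma:=-b'$ satisfy $b''+bb'=2w'$ and $\gamma''+b\gamma'=\gamma^2-2w''$. The function $\gamma$ is non-increasing, and $\gamma(r)\ge c(1+r)^{-3}$.*

*Proof.* Both equations follow from $\gamma=b^2/2-2w$. The function $\gamma\psi^2=2(\psi'^2-w\psi^2)$ vanishes at zero and has derivative $-2w'\psi^2>0$. So $\gamma>0$. Convexity of $\psi$ and a Riccati comparison on $[r/2,r]$ give
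$$2/r\le b(r)\le4/r+2\sqrt{w(r/2)} .$$
In particular, $\gamma$ is unbounded near zero and tends to zero at infinity.

If $\gamma$ were not monotone, it would have a local minimum at some $r_1$ and a local maximum at some $r_2>r_1$, with $\gamma(r_1)<\gamma(r_2)$. The second equation would give $\gamma(r_1)^2\ge2w''(r_1)\ge2w''(r_2)\ge\gamma(r_2)^2$, a contradiction.

Finally, let $r\ge1$ and $r':=Cr^2$ with $C$ large. Then $r'\gamma(r)\ge b(r)-b(r')\ge1/r$. ∎

**Lemma A.3.** (i) *A state on the fermionic Fock space over $L^2(0,L)$ with Neumann kinetic energy $T$ satisfies $S\le\tau T+C(1+L\tau^{-1/2})$ for every $\tau>0$. The states with $T\le T_0$ form a compact set in trace norm, and $S$ is continuous on it.*

(ii) *Divide an interval into cells $i=1,2,\dots$ of lengths between $1$ and $2$. Suppose that a one-particle state gives cell $i$ a probability $P_i\le Ce^{-ci}$ and has kinetic energy at most $C$ in each cell. Then its entropy is bounded by a constant.*

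*Proof.* (i) The logarithm of the partition function at inverse temperature $\tau$ is at most $C(1+L\tau^{-1/2})$. The bound is the Gibbs variational principle. Compactness and continuity hold whenever the partition function is finite for all $\tau>0$ [We].

(ii) Removing the matrix elements between different cells does not lower the entropy. The Gibbs principle in each cell then gives
$$S\le\sum_iP_i\Big(C-\ln P_i+\tfrac12\ln(1+C/P_i)\Big)\le C .\qquad∎$$
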